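\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\Hc}{\mathcal H}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Arf}{Arf}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The Cardy--Peschel formula]{Alvarez boundary conditions and the Cardy--Peschel formula for the critical Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Cardy--Peschel formula for the free energy of the critical Ising model on polygons with arbitrary angles, and on polyhedral surfaces of any topology. The constant term is expressed through zeta regularized determinants of Dolbeault laplacians on spin bundles with Alvarez boundary conditions. As applications we obtain an explicit formula for simply connected polygons, and the convergence to theta constants observed by Costa-Santos and McCoy in higher genus.
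\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected oriented surface, possibly with boundary, assembled from finitely many euclidean rectangles and acute triangles. Any two of these are to meet in a common edge, a common vertex, or not at all. We call $M$ a \emph{tiled surface}. Every polygon and every polyhedral surface can be tiled in this way \cite{BZ}. Cut each tile into $N^2$ congruent \emph{cells} similar to it, and put a spin $s_Q=\pm1$ in each cell $Q$. If a side $e$ of $Q$ subtends the angle $2\theta_{Q,e}$ at the circumcenter, set $t_{Q,e}=\tan(\theta_{Q,e}/2)$. The partition function of the critical Ising model with free boundary is
$$
Z_N=\sum_{s}\exp\Bigl(\sum_{e=Q\cap Q'}\beta_e\,s_Qs_{Q'}\Bigr),\qquad
\tanh\beta_e=x_e=\sqrt{t_{Q,e}\,t_{Q',e}}\,.
$$
For squares $x_e=\sqrt2-1$ is the critical point of the square lattice, and for equilateral triangles $x_e=1/\sqrt3$ is that of the hexagonal lattice. In general these are the critical weights of \cite{Lis2}. In this paper we find the asymptotics of $\log Z_N$ through the constant term.

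Let $\omega_p$ be the total angle at a vertex $p$ of the tiling. Put $\ell_p=\pi$ if $p\in\partial M$, and $\ell_p=2\pi$ otherwise. Cardy and Peschel \cite{CP} predicted from conformal field theory that $p$ contributes
\begin{equation}\label{eqn:cp}
\frac{c\,\omega_p}{24\pi}\Bigl(\frac{\ell_p^2}{\omega_p^2}-1\Bigr)\log N
\end{equation}
to $\log Z_N$, where $c=1/2$ is the central charge. For the Ising model, the expansion on the torus goes back to Ferdinand and Fisher \cite{FF}. Rectangles have been treated by transfer matrices \cite{Bax,Hu}, and other shapes numerically \cite{WIG}. We know of no proof of \eqref{eqn:cp} for a polygon with a reentrant corner, or for a surface with a cone point. The corresponding problem for spanning trees, where the operator is the scalar laplacian, is solved in \cite{DD,Ke,Fi,IK}.

Our starting point is a construction of Wentworth \cite{W}. A framing of a holomorphic line bundle near the boundary turns $\bar\partial$ into a real operator with local elliptic boundary conditions, the \emph{Alvarez boundary conditions}. The associated laplacian has a determinant with a local conformal anomaly. We apply this to spin bundles. Let $g$ be the genus of the closed surface $\widehat M$ obtained by capping off $\partial M$. For a spin structure $S$ on $\widehat M$, let $D_S$ be the Dolbeault laplacian of $S\to M$ with Alvarez boundary conditions, in the flat metric of $M$ (see Section \ref{sec:dirac}). We put $\Det D_S=0$ if $D_S$ has a kernel. The \emph{star} of a vertex is the union of the tiles containing it.

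\begin{theorem}\label{thm:main}
For every tiled surface there are constants $f_2,f_1,C$ and $\kappa>0$ such that
\begin{align*}
\log Z_N={}&f_2N^2+f_1N+\sum_p\frac{\omega_p}{48\pi}\Bigl(\frac{\ell_p^2}{\omega_p^2}-1\Bigr)\log N+C\\
&+\log\Bigl(2^{-g}\sum_S(-1)^{\Arf(S)}(\Det D_S)^{1/4}\Bigr)+O(N^{-\kappa}).
\end{align*}
Each of $f_2,f_1,C$ is a sum over the vertices of numbers depending only on their stars. If all tiles are unit squares, then $f_2$ and $f_1$ are universal multiples of $\area(M)$ and ${\rm length}(\partial M)$, and $C$ is a sum over the corners and cone points of constants depending only on $(\ell_p,\omega_p)$.
\end{theorem}

All nonlocal information about $M$ is thus carried by the determinants. We do not evaluate the local constants. For a planar domain there is only one spin structure, and in the simply connected case its determinant is explicit.

\begin{theorem}\label{thm:polygon}
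Let $M$ be a simply connected polygon with angles $\pi b_j$. Let $f$ be a conformal map from the unit disk onto $M$, so that $f'(w)=A\prod_j(1-w/w_j)^{b_j-1}$. Set $A_j=|A|\prod_{k\ne j}|w_j-w_k|^{b_k-1}$. Then for a universal function $\Gamma$,
$$
\tfrac14\log\Det D_S=\frac1{24}\log|A|+\frac1{48}\sum_j\Bigl(\frac1{b_j}-1\Bigr)\log A_j+\sum_j\Gamma(b_j).
$$
\end{theorem}

For an $a\times a'$ rectangle this gives a constant multiple of $a^{1/8}\eta(ia'/a)^{-1/4}$ for $(\Det D_S)^{1/4}$, as predicted in \cite{KV}. Formulas of the same kind for the scalar laplacian appear in \cite{AS}.

On a surface of genus $g$, the partition function is a combination of $4^g$ Pfaffians $\tau_{S,N}$, one for each spin structure (see Theorem \ref{thm:kw}). Costa-Santos and McCoy \cite{CSM} found numerically in genus two that their ratios tend to ratios of theta constants. For related results on Temperleyan dimers see \cite{Bas}.

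\begin{corollary}\label{cor:theta}
Let $M$ be closed of genus $g\geq1$, with period matrix $\Omega$. Then
$$
\frac{\tau_{S,N}}{\sum_{S'}\tau_{S',N}}=\frac{|\vartheta[S](0,\Omega)|}{\sum_{S'}|\vartheta[S'](0,\Omega)|}+O(N^{-\kappa}).
$$
\end{corollary}

The Alvarez condition on a spin bundle is known in the Ising literature as the Riemann boundary condition for the fermion \cite{Sm,HS}. We use its locality in two ways. In Section \ref{sec:gluing} it permits cutting and pasting near a corner, which determines the coefficient in \eqref{eqn:cp}. This is a rigorous form of the argument of \cite{CP}. In Section \ref{sec:lattice} it says exactly that the averages of a spinor over the sides of the cells lie in the domain of the Kac--Ward operator. A contraction estimate then gives norm resolvent convergence with a rate, for all angles at once. Side averages are borrowed from the finite element method \cite{CR}. The passage from heat traces to determinants in Section \ref{sec:asymptotics} follows the strategy of \cite{Fi,IK}.

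\section{The boundary value problem}\label{sec:dirac}

\subsection{Framed boundary conditions}
Let $M$ be a compact Riemann surface, possibly with boundary, and let $S$ be a square root of the canonical bundle $K$. In a coordinate $z=x+iy$, write a conformal metric as $\rho=e^{2\sigma}|dz|^2$, and a section of $S\oplus\overline S$ as $\Psi=(u\,(dz)^{1/2},v\,(d\bar z)^{1/2})$. Set
$$
\D\Psi=e^{-\sigma}(-2\partial_zv,\ 2\partial_{\bar z}u),\qquad
\|\Psi\|^2=\int(|u|^2+|v|^2)\,e^\sigma dx\,dy.
$$
Let $\nu$ be the euclidean outward unit normal in the coordinate $z$, regarded as a complex number. We impose
\begin{equation}\label{eqn:bc}
u+\bar\nu v=0\quad\text{on }\partial M.
\end{equation}
This condition is independent of $z$ and $\rho$. For smooth $\rho$ it is elliptic and makes $\D$ self-adjoint. We put $D_S=\D^2$.

The involution $(u,v)\mapsto(\bar v,\bar u)$ preserves \eqref{eqn:bc} and anticommutes with $\D$. A fixed point $(u,\bar u)$ satisfies \eqref{eqn:bc} if and only if $u^2\nu\le0$. Up to a constant phase, this says that $u\,(dz)^{1/2}$ is a real multiple of the square root of the framing $-i\,dw/w$ of $K$, where $w$ is an annular coordinate. Hence $D_S$ is the complexification of the real laplacian on $S$ with Alvarez boundary conditions \cite[\S2.2--2.3]{W}. The square root of the framing is defined only up to sign, which does not affect the boundary condition.

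We specialize the heat expansion of \cite[\S2.3]{W} to $S$, where in the notation used there $\Omega_{L,h}=-R/4$ and $\nu_{L,h}=k/2$. Here $R$ and $k$ are the scalar and geodesic curvatures. For smooth $\rho$ and $\chi$ the result is
\begin{equation}\label{eqn:smooth}
\Tr(\chi e^{-tD_S})=\frac1{2\pi t}\int_M\chi\,dA-\frac1{24\pi}\int_M\chi R\,dA-\frac1{12\pi}\int_{\partial M}\chi k\,ds+O(t^{1/2}),
\end{equation}
uniformly for $\chi$ in bounded subsets of $C^\infty$.

\subsection{Conical metrics}
\begin{definition}
A conformal metric is {\bf conical} if it is smooth except at finitely many points, near each of which it is a constant multiple of $|w|^{2b-2}|dw|^2$, with $b>0$. Here $w$ is a coordinate on a half-disk $(\ell=\pi)$ or on a disk $(\ell=2\pi)$. The pair $(\ell,b)$ is the {\bf type} of the point.
\end{definition}

The metric of a tiled surface is conical, with $b_p=\omega_p/\ell_p$. For a conical metric write $\rho=e^{2\sigma}\rho_0$ with $\rho_0$ smooth, so that $\D=e^{-\sigma}\D_0$. Let $W^r$ be the space of $W^{1,r}(M,\rho_0)$ sections satisfying \eqref{eqn:bc}. We take as the domain of $\D$ the set of $\Psi\in W^{4/3}$ with $\|\D\Psi\|<\infty$. It is preserved by multiplication by $\rho$-Lipschitz functions, since $W^{4/3}\subset L^4$ and $e^\sigma\in L^2$.

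\begin{proposition}\label{prop:domain}
The operator $\D$ is self-adjoint with discrete spectrum. Moreover:
\begin{enumerate}
\item The number of eigenvalues in $[-\Lambda,\Lambda]$ grows at most polynomially in $\Lambda$.
\item If $M$ is a tiled surface, there is $q\in(4/3,2)$ with $\|\nabla\Psi\|_{L^q}\le C(\|\Psi\|+\|\D\Psi\|)$ on the domain. Here the gradient and the norm are taken in flat coordinates.
\item The kernel is independent of $\rho$, and is zero if $\partial M\neq\emptyset$. When it is zero, all eigenvalues satisfy $\lambda^2\area(M,\rho)\geq c$, where $c>0$ depends only on the Riemann surface and $S$.
\end{enumerate}
\end{proposition}

\begin{proof}
Green's formula holds on $W^{4/3}$, so $\D$ is symmetric. Choose $s>2$ with $e^\sigma\in L^s(\rho_0)$, and set $1/r=1/2+1/(2s)$. Then $4/3<r<2$. By elliptic theory, $\D_0:W^r\to L^r$ is Fredholm of index zero. Multiplication by $e^\sigma$ is compact between these spaces because $s>2$. So $\D_0\pm ie^\sigma$ has index zero, and it is injective by symmetry. If $\|\Phi\|<\infty$, then $e^\sigma\Phi\in L^r$ by H\"older's inequality. Thus $\D\pm i$ is onto. It follows that $\D$ is self-adjoint and that its domain embeds continuously in $W^r$.

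Elements of the unit ball of $W^r$ are approximated in $L^4$, and hence in $\|\cdot\|$, to within $O(h^{3/2-2/r})$ by sections that are piecewise constant on a mesh of size $h$. These form a space of dimension $O(h^{-2})$. The min--max principle gives discreteness and (1).

For (2), let $\Psi_0$ denote the components in the coordinate $w$ at a vertex. The flat coordinate is a multiple of $w^b$, so
$$
|\nabla\Psi|\le Ce^{-3\sigma/2}H,\qquad H=|\nabla_w\Psi_0|+|\Psi_0|/|w|.
$$
By the Sobolev and H\"older inequalities, $H\in L^{r'}$ for every $r'<r$. Now $\int|\nabla\Psi|^qdA_\rho\le C\int e^{(2-3q/2)\sigma}H^qdA_{\rho_0}$. The exponent $2-3q/2$ vanishes at $q=4/3<r$, so H\"older's inequality bounds the integral for $q$ slightly larger.

For (3), we have $\ker\D=\ker\D_0$. For $\Psi$ in the kernel, $u\bar v\,dz$ is a holomorphic one-form. On the boundary it equals $-i|u|^2|dz|$, so by Stokes' theorem $u=v=0$ there, and then $\Psi=0$. Finally, if the kernel is zero and $\D\Psi=\lambda\Psi$, then in the metric $\rho_0$
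$$
\|\Psi\|_{L^4}\le C\|\D_0\Psi\|_{L^{4/3}}\le C|\lambda|\,\|e^\sigma\|_{L^2}\|\Psi\|_{L^4}.\qedhere
$$
\end{proof}

The last estimate is a rough form of B\"ar's inequality \cite{Bar}.

\subsection{Heat kernels}
The next lemma is the finite propagation argument of \cite{CGT}.

\begin{lemma}\label{lem:local}
Let $|\chi|\le1$. Suppose that the $L$-neighborhood of the support of $\chi$ is identified, together with its spin structure, in two conical surfaces with operators $\D$ and $\D'$. Then for $t\le L^2$ and all large $n$,
$$
\bigl|\Tr(\chi e^{-t\D^2})-\Tr(\chi e^{-t\D'^2})\bigr|\le C_n\Bigl(\frac t{L^2}\Bigr)^n\Bigl(\Tr(1+L|\D|)^{-n}+\Tr(1+L|\D'|)^{-n}\Bigr).
$$
\end{lemma}

\begin{proof}
A Lipschitz function $\phi$ preserves the domain, and $\|[\D,\phi]\|\le\sup|d\phi|$. By the usual energy estimate $e^{is\D}$ propagates with speed one, so $e^{is\D}\chi=e^{is\D'}\chi$ for $|s|<L$. Write $e^{-t\lambda^2}=(4\pi t)^{-1/2}\int e^{-s^2/4t}e^{is\lambda}ds$, and insert a smooth cutoff equal to $1$ on $|s|\le L/2$ and supported in $|s|<L$. The part that is kept contributes equally to the two traces. The remainder is bounded by $C_n(t/L^2)^n(1+L|\lambda|)^{-n}$.
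\end{proof}

\begin{proposition}\label{prop:heat}
There are constants $c(\ell,b)$, with $c(\ell,1)=0$, such that for a conical metric and a smooth function $\chi$ constant near the singular points,
$$
\Tr(\chi e^{-tD_S})=\frac1{2\pi t}\int_M\chi\,dA+a(\chi)+O(t^{1/2}),
$$
where
$$
a(\chi)=-\frac1{24\pi}\int_M\chi R\,dA-\frac1{12\pi}\int_{\partial M}\chi k\,ds+\sum_p\chi(p)\,c(\ell_p,b_p).
$$
\end{proposition}

\begin{proof}
If $\chi$ vanishes near the singular points, this follows from \eqref{eqn:smooth} and Lemma \ref{lem:local}. It remains to treat a cutoff $\chi(r)$, where $r$ is the distance to $p$, supported well inside the conical neighborhood of $p$. Let $G(t)=\Tr(\chi e^{-tD_S})-(2\pi t)^{-1}\int\chi\,dA$.

For $1\le\mu\le2$, write $\chi(r)$ as the sum of $\chi(\mu r)$ and $\chi(r)-\chi(\mu r)$. The contribution of the first function to $G(t/\mu^2)$ is the quantity $G(t)$ for the metric $\mu^2\rho$. By Lemma \ref{lem:local} this is $G(t)+O(t)$. The second function is supported where $R=k=0$, so it contributes $O(t^{1/2})$. Thus $G(t/\mu^2)-G(t)=O(t^{1/2})$ uniformly in $\mu$, and $G$ converges at this rate as $t\to0$. By the same two facts, the limit is independent of the cutoff and of the rest of the surface.
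\end{proof}

When the kernel is zero, $\zeta(s)=\Tr D_S^{-s}$ therefore continues analytically to $s=0$, with $\zeta(0)=a(1)$. We set $\log\Det D_S=-\zeta'(0)$.

Now let $e^{2\sigma}\rho$ be a smooth family of metrics, with $\sigma$ smooth and constant near the singular points. The operators are unitarily equivalent to $e^{-\sigma/2}\D e^{-\sigma/2}$, which have a common domain. By Duhamel's formula the derivative of $\Tr e^{-tD_S}$ is $2t\Tr(\dot\sigma D_Se^{-tD_S})$. Hence
\begin{equation}\label{eqn:var}
(\log\Det D_S)^{\displaystyle\cdot}=-2a(\dot\sigma).
\end{equation}
For smooth metrics this integrates to the Polyakov--Alvarez formula of \cite[\S2.4]{W}. On the unit disk $\mathbb D$ it reads
\begin{equation}\label{eqn:pa}
\log\frac{\Det D_S(e^{2\sigma}|dw|^2)}{\Det D_S(|dw|^2)}=\frac1{12\pi}\int_{\mathbb D}|\nabla\sigma|^2+\frac1{6\pi}\int_{\partial\mathbb D}\sigma .
\end{equation}

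\section{Factorization of determinants}\label{sec:gluing}

\subsection{The gluing formula}
Let $I_\pi=[0,\pi]$ and $I_{2\pi}=\R/2\pi\Z$. A \emph{cap} of type $(\ell,b)$ is $[0,\infty)\times I_\ell$, completed by a point at infinity, with a metric $e^{2\varphi(s)}(ds^2+d\phi^2)$. We require that $\varphi=0$ near $s=0$ and $\varphi'=-b$ for large $s$. A \emph{base} is what remains when a cap is removed from a conical surface with a spin structure satisfying $\ker\D=0$.

Given a base $X$ and a cap $Y$ with the same $\ell$, join them by a flat neck $[0,T]\times I_\ell$. The resulting Riemann surface and spin structure do not depend on $Y$ or $T$. Let $d(X,Y,T)$ be the value of $\log\Det D_S$ on it.

\begin{theorem}\label{thm:gluing}
The difference $d(X,Y,T)-d(X,Y',T)$ depends only on $Y$ and $Y'$. Furthermore,
\begin{equation}\label{eqn:corner}
c(\ell,b)=\frac{\ell}{24\pi}\Bigl(b-\frac1b\Bigr).
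\end{equation}
\end{theorem}

\begin{proof}
We first show that for $T'=T$ or $T'=2T$,
\begin{equation}\label{eqn:four}
d(X,Y,T)-d(X,Y',T)-d(X',Y,T')+d(X',Y',T')\longrightarrow0\quad\text{as }T\to\infty.
\end{equation}
On each of the four surfaces choose a partition of unity $\sum\chi_j^2=1$ with $O(T)$ elements, bounded gradients and bounded overlap. We may arrange that each support is isometric to part of one of finitely many fixed surfaces. Since $\sum\|\D\chi_j\Psi\|^2\le2\|\D\Psi\|^2+C\|\Psi\|^2$, the min--max principle and Proposition \ref{prop:domain}(1) give $\Tr(1+|\D|)^{-n}\le CT$ for large $n$.

Let $\delta(t)$ be the combination of heat traces corresponding to \eqref{eqn:four}. Split each trace at distance $T/2$ from the cap. The eight pieces cancel in pairs by Lemma \ref{lem:local} with $L=T/4$, so $|\delta(t)|\le C_nT(t/T^2)^n$ for $t\le T^{3/2}$. By Proposition \ref{prop:domain}(3), each heat trace is at most $CTe^{-ct/T}$ for $t\geq T^{3/2}$. The left side of \eqref{eqn:four} equals $-\int_0^\infty\delta(t)\,dt/t$, and so it tends to zero.

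Next extend $\varphi$ by zero to $s\le0$. Inserting the neck replaces $\varphi(s)$ by $\varphi(s-T)$. This is a conformal variation with $\dot\sigma=-\varphi'$, which equals $b$ near the tip. On the cap $R\,dA=-2\varphi''ds\,d\phi$ and $k=0$, so $\int\dot\sigma R\,dA=\ell b^2$. By \eqref{eqn:var},
$$
\frac{\partial}{\partial T}\,d(X,Y,T)=\frac{\ell b^2}{12\pi}-2b\,c(\ell,b).
$$
Taking $X'=X$ and $T'=2T$ in \eqref{eqn:four} shows that this slope is the same for all caps. For $b=1$ it is $\ell/12\pi$, which proves \eqref{eqn:corner}. It also follows that $d(X,Y,T)-d(X,Y',T)$ is independent of $T$. Then \eqref{eqn:four} with $T'=T$ shows that it is independent of $X$.
\end{proof}

In particular, on a tiled surface
\begin{equation}\label{eqn:theta}
\theta(t):=\Tr e^{-tD_S}=\frac{\area(M)}{2\pi t}+\zeta_0+O(t^{1/2}),\qquad
\zeta_0=-\sum_p\frac{\omega_p}{24\pi}\Bigl(\frac{\ell_p^2}{\omega_p^2}-1\Bigr).
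\end{equation}

\subsection{Smoothing a vertex}
Fix a smooth function $\psi_b$ that equals $\log b-bs$ for $s\le0$ and has derivative $-1$ for large $s$. Near a point $p$ of type $(\ell,b)$, write the distance to $p$ as $r=\varepsilon e^{-bs}$. Let $\rho^\varepsilon$ be obtained from $\rho$ by using $\varepsilon^2e^{2\psi_b(s)}(ds^2+d\phi^2)$ on $\{r\le\varepsilon\}$. This metric is smooth at $p$.

\begin{corollary}\label{cor:smoothing}
Suppose $\ker\D=0$. For small $\varepsilon$ and a constant $C(\ell,b)$,
$$
\log\Det D_S(\rho)-\log\Det D_S(\rho^\varepsilon)=C(\ell,b)+\frac{\ell(b-1)^2}{12\pi b}\log\varepsilon.
$$
\end{corollary}

\begin{proof}
The smoothed region has $\int R\,dA=-2\ell(b-1)$. The values of $a(1)$ for $\rho$ and $\rho^\varepsilon$ therefore differ by
$$
c(\ell,b)-\frac{\ell(b-1)}{12\pi}=-\frac{\ell(b-1)^2}{24\pi b}.
$$
Multiplying both metrics by $\varepsilon^{-2}$ and using \eqref{eqn:var} accounts for the logarithm, and reduces us to $\varepsilon=1$. Now multiply both metrics by a fixed radial conformal factor, equal to $1$ outside $\{1<r<3\}$, which makes them equal to $ds^2+d\phi^2$ near $r=2$. By \eqref{eqn:var} the difference is unchanged. The two surfaces then have a common base, and caps depending only on $(\ell,b)$. Apply Theorem \ref{thm:gluing}.
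\end{proof}

\subsection{Proof of Theorem \ref{thm:polygon}}
Let $\sigma=\log|f'|$. Smooth every vertex at scale $\varepsilon$, and write the resulting metric as $e^{2\sigma_\varepsilon}|dw|^2$. Then $\sigma_\varepsilon=\sigma$ outside neighborhoods $U_j$ of the points $w_j$. As $\varepsilon\to0$, $U_j$ is asymptotic to a half-disk of radius $r_j$, where $A_jr_j^{b_j}=b_j\varepsilon$.

The uniformizing coordinate at a vertex is a holomorphic function of $w$ across $w_j$, by reflection. Hence $\int_{U_j}|\nabla\sigma_\varepsilon|^2$ tends to $\pi\int_0^\infty(\psi_{b_j}'+1)^2ds$, which depends only on $b_j$. Also $\int_{\partial\mathbb D}\sigma_\varepsilon\to2\pi\log|A|$. On the unit circle $\partial_n\sigma=\frac12\sum(b_j-1)=-1$. By Green's formula,
$$
\int_{\mathbb D\setminus\bigcup U_j}|\nabla\sigma|^2=-2\pi\log|A|-\pi\sum_j(b_j-1)\bigl(\log A_j+(b_j-1)\log r_j\bigr)+o(1).
$$
Substitute $\log r_j=b_j^{-1}\log(b_j\varepsilon/A_j)$ and apply \eqref{eqn:pa}. Up to $o(1)$, a universal constant, and constants depending on the individual $b_j$, the logarithm of the smoothed determinant is
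$$
\frac16\log|A|+\frac1{12}\sum_j\Bigl(\frac1{b_j}-1\Bigr)\log A_j-\frac1{12}\sum_j\frac{(b_j-1)^2}{b_j}\log\varepsilon.
$$
Corollary \ref{cor:smoothing}, applied at each vertex in turn, cancels the last term. The universal constant can be absorbed into $\Gamma$, because $\sum(1-b_j)=2$.\qed

\section{The Kac--Ward operator}\label{sec:lattice}

From now on $M$ is a tiled surface. Constants may depend on $M$ but not on $N$.

\subsection{A single cell}
On a cell $Q$ choose a flat coordinate $z$, and trivialize $S$ by $(dz)^{1/2}$. Let $\nu_e$ be the outward unit normal of the side $e$, and $|e|$ its length. Let $\F_Q$ be the space of functions $e\mapsto F_e$ on the sides of $Q$, with values in the parallel sections of $S$. Write
$$
[F]=\frac1{|\partial Q|}\sum_e|e|F_e,\qquad |F|_Q^2=[\,|F|^2].
$$
Since $[\nu]=0$, the map $\iota(u,v)_e=u+\bar\nu_ev$ is an isometry into $\F_Q$, with adjoint $\iota^*F=([F],[\nu F])$. It does not depend on $z$. Set $\Pi=\iota\iota^*$ and $\Pi^\perp=I-\Pi$. Define
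$$
(BF)_e=\sum_{e'\ne e}\sqrt{t_{Q,e}\,t_{Q,e'}\,|e'|/|e|}\ \exp\bigl(\tfrac i2\angle(-\nu_e,\nu_{e'})\bigr)F_{e'},
$$
where the turning angle $\angle$ lies in $(-\pi,\pi)$. The norm of such matrices was computed by Lis \cite{Lis1}. We also need the extremal eigenvectors.

\begin{lemma}\label{lem:cell}
The operator $B$ is self-adjoint, $B\iota(u,v)=\iota(u,-v)$, and $\|B\Pi^\perp\|<1$.
\end{lemma}

\begin{proof}
Number the sides $1,\dots,n$ counterclockwise. Let the vertices have angular positions $\gamma_0<\dots<\gamma_n=\gamma_0+2\pi$ on the circumcircle. Then $\gamma_e-\gamma_{e-1}=2\theta_e$, and $\nu_e=e^{i\alpha_e}$ with $\alpha_e=(\gamma_e+\gamma_{e-1})/2$. In the variables $\sqrt{|e|}F_e$ the entries of $B$ are
$$
-i\sgn(e'-e)\sqrt{t_et_{e'}}\,e^{i(\alpha_{e'}-\alpha_e)/2},
$$
so $B$ is self-adjoint. Put $y_e=\sqrt{t_e|e|}\,e^{i\alpha_e/2}F_e$ and $Y_e=\frac12(\sum_{e'\le e}y_{e'}-\sum_{e'>e}y_{e'})$. The equation $BF=\mu F$ becomes
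$$
(\mu-it_e)Y_e=(\mu+it_e)Y_{e-1},\qquad Y_n=-Y_0.
$$
For $\mu\ne0$ it has a nonzero solution, unique up to scale, exactly when $\sum_e2\arctan(t_e/\mu)\equiv\pi\pmod{2\pi}$. Since $\sum\theta_e=\pi$, this holds for $\mu=\pm1$ and fails for $|\mu|>1$. For $\mu=\pm1$ we have $Y_e=e^{\pm i\gamma_e/2}$. As $|e|$ is proportional to $\sin\theta_e$, these give $F_e$ proportional to $1$ and to $\bar\nu_e$, respectively.
\end{proof}

\subsection{The Kac--Ward formula}
Let $\Hc_N\subset\bigoplus_Q\F_Q$ be the subspace of those $F$ that vanish on all sides contained in $\partial M$. We use two norms,
$$
\|F\|^2=\sum_Q|Q|\,|F|_Q^2,\qquad\|F\|_\partial^2=\sum_Q|\partial Q|\,|F|^2_Q,
$$
and note that $\|F\|_\partial^2\asymp N\|F\|^2$. Regard $\Hc_N$, with the first norm, as a subspace of $\Hc=\bigoplus_QL^2(Q;\F_Q)$. Let $P$ be the orthogonal projection onto it. The map $\iota$ embeds $L^2(M,S\oplus\overline S)$ isometrically in $\Hc$.

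For an interior side $e=Q\cap Q'$ put $(JF)_{Q,e}=F_{Q',e}$, using parallel transport across $e$. This is a unitary involution of $\Hc_N$ for $\|\cdot\|_\partial$. Define
$$
T_S=JPB,\qquad\K_N=\frac{|\partial Q|}{2|Q|}\,(J-PB)\qquad\text{on }\Hc_N,
$$
where the scalar factor acts cell by cell. Then $\K_N$ is self-adjoint for $\|\cdot\|$, and $T_S$ is a contraction for $\|\cdot\|_\partial$.

Let $G_N\subset\widehat M$ be the graph joining the circumcenters of adjacent cells. Pairs $(Q,e)$ with $e$ interior are its oriented edges, and $T_S$ is supported on non-backtracking steps. The product of the entries of $T_S$ along a closed path is $\prod x_e$ times a phase. This phase is half the total turning combined with the holonomy of $S^{-1}$, so it is the monodromy $\pm1$ of a continuous square root of the tangent vector. Thus $T_S$ is a Kac--Ward matrix for the spin structure $S$, and the following applies.

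\begin{theorem}[\cite{KW,Ci}; see also \cite{CCK}]\label{thm:kw}
Let $\xi$ range over the even subgraphs of $G_N$, and put $x(\xi)=\prod_{e\in\xi}x_e$. Let $q_S$ be the quadratic form of $S$ on $H_1(\widehat M,\Z/2)$, and $\tau_{S,N}=\sum_\xi(-1)^{q_S(\xi)}x(\xi)$. Then
$$
\det(I-T_S)=\tau_{S,N}^2,\qquad\sum_\xi x(\xi)=2^{-g}\sum_S(-1)^{\Arf(S)}\tau_{S,N}.
$$
These are polynomial identities in the edge weights.
\end{theorem}

Since $\det(I-\lambda T_S)\ne0$ for $0\le\lambda<1$, we have $\tau_{S,N}\geq0$. Let $\mathsf K_N=\K_N/N$. The high temperature expansion and the identity $J-PB=J(I-T_S)$ give
\begin{equation}\label{eqn:prefactors}
Z_N=\prod_Q2\ \prod_e\cosh\beta_e\ \sum_\xi x(\xi),\qquad
\tau_{S,N}^4=\det\mathsf K_N^2\prod_{(Q,e)}\Bigl(\frac{2N|Q|}{|\partial Q|}\Bigr)^2,
\end{equation}
where $e$ runs over interior sides. By counting cells and sides, the logarithm of each product is a linear combination of $N^2$ and $N$. Its coefficients are sums of contributions from the tiles and from their edges.

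\subsection{Convergence of resolvents}

\begin{lemma}\label{lem:heavy}
For $F\in\Hc_N$ we have $\|\Pi^\perp F\|^2\le CN^{-1}\|F\|\,\|\K_NF\|$.
\end{lemma}

\begin{proof}
There are finitely many cell shapes. By Lemma \ref{lem:cell} there is $c>0$ with
$$
c\,\|\Pi^\perp F\|_\partial^2\le\|F\|_\partial^2-\|BF\|_\partial^2\le\|F\|_\partial^2-\|T_SF\|_\partial^2\le2\|F\|_\partial\|F-T_SF\|_\partial.
$$
The last factor is at most $CN^{-1}\|\K_NF\|_\partial$.
\end{proof}

Let $q$ be as in Proposition \ref{prop:domain}(2), and put $\alpha=3/2-2/q$. Then $0<\alpha<1/2$.

\begin{theorem}\label{thm:resolvent}
As operators on $\Hc$,
$$
\bigl\|(\K_N-i)^{-1}P-\iota(\D-i)^{-1}\iota^*\bigr\|\le CN^{-\alpha}.
$$
\end{theorem}

\begin{proof}
Let $\Psi=(u,v)$ be in the domain of $\D$, and let $u_e,v_e$ be its averages over the side $e$. Define
$$
H_{Q,e}=u_e+\bar\nu_ev_e,\qquad H'_{Q,e}=u_e-\bar\nu_ev_e.
$$
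The boundary condition \eqref{eqn:bc} implies that $H\in\Hc_N$. On interior sides $JH=H'$, since the normals of adjacent cells are opposite. Hence for all $F\in\Hc_N$,
\begin{equation}\label{eqn:xi}
\langle\K_NF,H\rangle=\langle F,\Xi\rangle,\qquad\Xi=\frac{|\partial Q|}{2|Q|}(H'-BH).
\end{equation}
By Lemma \ref{lem:cell} and Green's formula on $Q$,
$$
\iota^*(H'-BH)=\bigl(-2[\bar\nu v],\,2[\nu u]\bigr)=\frac2{|\partial Q|}\int_Q(-2\partial_zv,\,2\partial_{\bar z}u).
$$
Thus $\iota^*\Xi$ is exactly the average of $\D\Psi$ over each cell.

Let $m_Q=\int_Q|\nabla\Psi|$. The trace and Sobolev--Poincar\'e inequalities on $Q$ give $\|H-\iota\Psi\|_{L^2(Q)}\le Cm_Q$. Since $H'-BH$ vanishes when $\Psi$ is constant on $Q$, they also give $\|\Xi\|_{L^2(Q)}\le CNm_Q$. By H\"older's inequality and $q\le2$, we have $(\sum m_Q^2)^{1/2}\le CN^{2/q-2}\|\nabla\Psi\|_{L^q}$. So
\begin{equation}\label{eqn:interp}
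\|H-\iota\Psi\|\le CN^{-\alpha-1/2}\|\nabla\Psi\|_{L^q},\qquad\|\Xi\|\le CN^{1/2-\alpha}\|\nabla\Psi\|_{L^q}.
\end{equation}
Since $F$ is constant on cells, $\langle F,\Xi\rangle=\langle F,\iota\D\Psi\rangle+\langle\Pi^\perp F,\Xi\rangle$. Combining this with \eqref{eqn:xi}, \eqref{eqn:interp}, Lemma \ref{lem:heavy} and Proposition \ref{prop:domain}(2),
\begin{equation}\label{eqn:dual}
|\langle\K_NF,\iota\Psi\rangle-\langle F,\iota\D\Psi\rangle|\le CN^{-\alpha}(\|F\|+\|\K_NF\|)(\|\Psi\|+\|\D\Psi\|).
\end{equation}

Now take unit vectors $E\in\Hc$ and $\Phi\in L^2(M,S\oplus\overline S)$. Put $F=(\K_N-i)^{-1}PE$ and $\Psi=(\D+i)^{-1}\Phi$. Then \eqref{eqn:dual} says that
$$
\langle F,\iota\Phi\rangle=\langle PE,\iota\Psi\rangle+O(N^{-\alpha}).
$$
We may drop $P$ on the right, because $\|(I-P)\iota\Psi\|\le\|\iota\Psi-H\|$. Therefore $\iota^*F=(\D-i)^{-1}\iota^*E+O(N^{-\alpha})$ in norm. Finally $F=\iota\iota^*F+O(N^{-1/2})$ by Lemma \ref{lem:heavy}.
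\end{proof}

Let $\theta_N(t)=\Tr e^{-t\K_N^2}$, and recall $\theta(t)$ from \eqref{eqn:theta}.

\begin{corollary}\label{cor:traces}
There is $\eta_0>0$ such that $|\theta_N(t)-\theta(t)|\le CN^{-\eta_0}$ for $N^{-\eta_0}\le t\le N^{\eta_0}$. If $\ker\D=0$, then $\K_N^2\geq c>0$ for all large $N$.
\end{corollary}

\begin{proof}
Let $\mu_j^N$ and $\mu_j$ be the eigenvalues of $(1+\K_N^2)^{-1}$ and $(1+\D^2)^{-1}$ in decreasing order, the first list padded with zeros. Taking imaginary parts in Theorem \ref{thm:resolvent} gives $|\mu_j^N-\mu_j|\le CN^{-\alpha}$. This proves the second assertion.

By Proposition \ref{prop:domain}(1), $\mu_j\le Cj^{-\beta}$ for some $\beta\in(0,1]$. Put $\eta_0=\alpha\beta/4$. The function $\mu\mapsto e^{-t(1/\mu-1)}$ has Lipschitz constant $O(t+1/t)$ on $[0,1]$. So the terms with $j\le N^{\alpha/2}$ contribute $O(N^{\eta_0-\alpha/2})$ to the difference of the traces. The other eigenvalues of $\K_N^2$ and of $\D^2$ exceed $cN^{2\eta_0}$. There are $O(N^2)$ of the former, and the latter grow at least like a power of $j$. Their contributions are smaller than any power of $1/N$.
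\end{proof}

\section{Asymptotics of determinants}\label{sec:asymptotics}

\subsection{Closed walks}
The entries of $\mathsf K_N$ depend only on the tiles involved, and $\|\mathsf K_N\|\le\Lambda$ for some $\Lambda$ independent of $N$.

\begin{lemma}\label{lem:walks}
There is an integer $N_0$ such that for every polynomial $h$ of degree $m$ and all $N\geq N_0m$,
$$
\Tr h(\mathsf K_N)=A_2(h)N^2+A_1(h)N+A_0(h).
$$
The $A_j(h)$ are independent of $S$. Each is a sum over the vertices of terms depending only on $h$ and the star.
\end{lemma}

\begin{proof}
The trace of $\mathsf K_N^m$ is a weighted sum over closed walks of length $m$ on the pairs $(Q,e)$. We sort the walks by the edges of the tiling that contain a side used by the walk.

If there is no such edge, the walk lies in one tile. The number of its admissible translates in that tile has the form $(N-a)(N-a')$ for a rectangle, and $\binom{N-a}2$ for a triangle, with $a,a'=O(m)$.

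If there is exactly one such edge, the walk lies in the two tiles adjacent to it. It has $N-a$ admissible translates along the edge, with $a=O(m)$.

If there are at least two such edges and $N_0$ is large, the walk stays within $O(m)$ cells of their common vertex. The total weight of these walks is independent of $N$.

Translation does not change the weight. Each walk lies in a disk or half-disk, so its weight is the same for all $S$. To finish, divide the contribution of each tile and of each edge equally among its vertices.
\end{proof}

\begin{remark}\label{rem:squares}
Suppose all tiles are unit squares. By the proof, $A_2$ is a multiple of the area, and $A_1$ is a linear combination of the area and the boundary length. On a flat torus the trace is a multiple of $N^2$, and on a flat cylinder it has no constant term. So $A_1$ is a multiple of the boundary length, and vertices with $\omega_p=\ell_p$ do not contribute to $A_0$.
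\end{remark}

Let $\Theta_N(s)=\Tr e^{-s\mathsf K_N^2}$, so that $\theta_N(t)=\Theta_N(N^2t)$.

\begin{proposition}\label{prop:local}
There are continuous functions $a_j(s)$, independent of $S$, with $a_j(s)=a_j(0)+O(s)$ as $s\to0$, such that for every $\eta>0$
\begin{equation}\label{eqn:local}
\Theta_N(s)=a_2(s)N^2+a_1(s)N+a_0(s)+O(sN^{-4}),\qquad0\le s\le N^{2-\eta}.
\end{equation}
Moreover there is $\kappa_1>0$ such that, as $s\to\infty$,
\begin{equation}\label{eqn:large}
a_2=\frac{\area(M)}{2\pi s}+O(s^{-1-\kappa_1}),\quad a_1=O(s^{-1/2-\kappa_1}),\quad a_0=\zeta_0+O(s^{-\kappa_1}).
\end{equation}
\end{proposition}

\begin{proof}
Expand $e^{-s\lambda^2}=\sum_m\alpha_m(s)h_m(\lambda)$ in the Chebyshev polynomials $h_m(\Lambda\cos\phi)=\cos m\phi$. Integrating by parts in $\phi$ gives $|\alpha_m(s)|\le C_n(s+s^n)m^{-2n}$ for all $m,n\geq1$. We have $|\Tr h_m(\mathsf K_N)|\le CN^2$. Applying Lemma \ref{lem:walks} at $N=N_0m$, $2N_0m$ and $3N_0m$ shows that $|A_j(h_m)|\le Cm^2$.

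Set $a_j(s)=\sum_m\alpha_m(s)A_j(h_m)$. Only the terms with $m>N/N_0$ contribute to the error in \eqref{eqn:local}. Their sum is at most $C_n(s+s^n)N^{5-2n}$, which is $O(sN^{-4})$ in the stated range when $n$ is large.

Now let $s$ be large, and put $N_1=\lceil s^{1/2+\eta'}\rceil$ for a small fixed $\eta'>0$. For $N=N_1,2N_1,3N_1$, the time $t=s/N^2\asymp s^{-2\eta'}$ lies in the range of Corollary \ref{cor:traces}. By that corollary, \eqref{eqn:theta} and \eqref{eqn:local}, there is $\kappa_1>0$ such that
$$
\Bigl(a_2(s)-\frac{\area(M)}{2\pi s}\Bigr)N^2+a_1(s)N+a_0(s)-\zeta_0=O(s^{-\kappa_1})
$$
for these three values of $N$. Solving for the coefficients gives \eqref{eqn:large}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We start from the identity
$$
\log\det\mathsf K_N^2=\int_0^\infty\bigl(\Theta_N(0)e^{-s}-\Theta_N(s)\bigr)\frac{ds}s,
$$
in which both sides may be $-\infty$. Choose $\eta>0$ much smaller than $\eta_0$ and $\kappa_1$, and split the integral at $s_0=N^2t_0$, where $t_0=N^{-\eta}$. Below, $\kappa>0$ may decrease from line to line.

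Let $F_j$ be the finite part at infinity of $\int_0^\infty(a_j(0)e^{-s}-a_j(s))\,ds/s$. By Proposition \ref{prop:local}, the integral over $[0,s_0]$ is
\begin{equation}\label{eqn:short}
F_2N^2+F_1N+F_0+\frac{\area(M)}{2\pi t_0}-\zeta_0\log(N^2t_0)+O(N^{-\kappa}).
\end{equation}
Up to an exponentially small term, the remaining integral is $-\int_{t_0}^\infty\theta_N(t)\,dt/t$.

Suppose that $\ker\D=0$. By Corollary \ref{cor:traces} we may replace $\theta_N$ by $\theta$ with error $O(N^{-\kappa})$, since both are negligible for $t\geq N^{\eta_0}$. The Mellin representation of $\zeta(s)$ and \eqref{eqn:theta} give
\begin{equation}\label{eqn:long}
-\int_{t_0}^\infty\theta(t)\frac{dt}t=\log\Det D_S-\frac{\area(M)}{2\pi t_0}+\zeta_0(\gamma+\log t_0)+O(t_0^{1/2}),
\end{equation}
where $\gamma$ is Euler's constant. If instead $\ker\D\ne0$, then $\theta\geq1$, and Corollary \ref{cor:traces} gives
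$$
-\int_{t_0}^\infty\theta_N(t)\frac{dt}t\le-\frac{\area(M)}{2\pi t_0}+\zeta_0\log t_0-\eta_0\log N+O(1).
$$
Adding \eqref{eqn:short}, we obtain in both cases
\begin{equation}\label{eqn:det}
\det\mathsf K_N^2=e^{F_2N^2+F_1N+F_0+\gamma\zeta_0}\,N^{-2\zeta_0}\bigl(\Det D_S+O(N^{-\kappa})\bigr).
\end{equation}

Take fourth roots, and use \eqref{eqn:prefactors} and $\tau_{S,N}\geq0$. This gives
\begin{equation}\label{eqn:tau}
\tau_{S,N}=e^{f_2'N^2+f_1'N+C}\,N^{-\zeta_0/2}\bigl((\Det D_S)^{1/4}+O(N^{-\kappa})\bigr),
\end{equation}
where $f_2'$, $f_1'$ and $C=(F_0+\gamma\zeta_0)/4$ are independent of $S$. Now sum over $S$ by Theorem \ref{thm:kw}. Since $\sum_\xi x(\xi)\geq\tau_{S,N}$ for each $S$, the combination $2^{-g}\sum_S(-1)^{\Arf(S)}(\Det D_S)^{1/4}$ is at least $\max_S(\Det D_S)^{1/4}$.

This maximum is positive. If $\partial M\ne\emptyset$, that follows from Proposition \ref{prop:domain}(3). If $M$ is closed, some spin bundle has no holomorphic sections: this is clear for $g=0$, and for $g\geq1$ the theta constants do not all vanish. We may therefore take logarithms, and \eqref{eqn:theta} and \eqref{eqn:prefactors} yield the stated expansion.

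It remains to check that the constants are local. Suppose a finite linear combination of tiled surfaces contains each star with total multiplicity zero. By Lemma \ref{lem:walks}, with a common $\Lambda$, the same combination of the functions $a_j$ vanishes. The same is then true of $\zeta_0$ and the $F_j$, and hence of $f_2$, $f_1$ and $C$. So these constants extend to linear functions of the multiplicities of the stars. For unit squares, Remark \ref{rem:squares} and the count of cells and sides in \eqref{eqn:prefactors} give the more precise statement.\qed

\begin{remark}
Suppose $M$ is a disk. Put the spins at the vertices of the cells instead, with couplings $e^{-2\beta_e^*}=x_e$ and all boundary spins equal to $+1$. The partition function is then $\exp(\sum\beta_e^*)\sum_\xi x(\xi)$. So Theorem \ref{thm:main} also holds for plus boundary conditions, with different $f_2$ and $f_1$.
\end{remark}

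\subsection{Proof of Corollary \ref{cor:theta}}
By \eqref{eqn:tau}, it suffices to show that $(\Det D_S)^{1/4}$ equals $|\vartheta[S](0,\Omega)|$ times a positive constant independent of $S$. Both vanish exactly when $h^0(S)>0$, by Riemann's theorem.

For two spin structures with $h^0=0$, the ratio of the determinants is unchanged by smoothing the cone points, by Corollary \ref{cor:smoothing}. By \eqref{eqn:var} it is also unchanged by smooth conformal deformations. We may therefore use the Arakelov metric, for which the induced metric on $S$ is admissible.

On a closed surface $\Det D_S=(\Det\square_S)^2$, where $\square_S=2\bar\partial^*\bar\partial$. The bosonization formula in degree $g-1$ (\cite{Fay}; see \cite[eq.~(1.3)]{W}) states that $\Det\square_S$ is the squared norm of the theta function at the half-period determined by $S$, times a constant independent of $S$. This norm is a fixed multiple of $|\vartheta[S](0,\Omega)|$.\qed

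\end{document}
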